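\documentclass[twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Cor}{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\bd}{\mathbb D}\newcommand{\ca}{\mathcal A}\newcommand{\cb}{\mathcal B}
\newcommand{\cc}{\mathcal C}\newcommand{\cd}{\mathcal D}\newcommand{\ce}{\mathcal E}
\newcommand{\cg}{\mathcal G}\newcommand{\cl}{\mathcal L}\newcommand{\cp}{\mathcal P}
\newcommand{\cq}{\mathcal Q}\newcommand{\cx}{\mathcal X}
\newcommand{\vep}{\varepsilon}\newcommand{\ov}{\overline}
\newcommand{\av}[1]{\langle #1\rangle}\newcommand{\ind}[1]{\mathbf 1_{#1}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Elliott's conjecture with ordinary averages]{On Elliott's conjecture with ordinary averages and orthogonality to deterministic sequences}
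\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Elliott's conjecture on correlations of bounded multiplicative functions, in its corrected form, for any number of factors and with ordinary averages. It follows from an inverse theorem for sequences which need only be multiplicative at small primes. The last step of the proof uses the recent zero-free half-plane for Dirichlet $L$-functions.

We deduce that every strongly aperiodic multiplicative function is orthogonal to all deterministic sequences, that all correlations of real bounded multiplicative functions have limits, and that the largest prime factors of $k$ consecutive integers are asymptotically independent.
\end{abstract}

\renewcommand{\abstractname}{Résumé}
\begin{abstract}
Nous démontrons la conjecture d'Elliott corrigée, à tout ordre et pour les moyennes ordinaires. Nous en déduisons que toute fonction multiplicative fortement apériodique est orthogonale aux suites déterministes.
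\end{abstract}

\section{Introduction}

\subsection{Correlations of multiplicative functions -- Elliott's conjecture}
Let $\bd$ be the closed unit disc. Chowla~\cite{Ch} predicted that the self-correlations of the Liouville function vanish. Elliott~\cite{El} predicted that multiplicative functions $f_i:\N\to\bd$ can only correlate if each of them imitates some $\chi(n)n^{it}$. Matomäki, Radziwiłł and Tao~\cite{MRT} showed that the hypothesis has to be uniform in $t$. Put
$$D(f,g;N)^2:=\sum_{p\le N}\frac{1-\Re f(p)\ov{g(p)}}p .$$
The function $f$ is \emph{strongly aperiodic} if $\inf_{|t|\le N}D(f,\chi(n)n^{it};N)\to\infty$ for each Dirichlet character $\chi$.

\begin{Th}\label{th:elliott}
Let $a_i\ge1$, $b_i\ge0$ $(1\le i\le k)$ be integers with $a_ib_j\ne a_jb_i$ for $i\neq j$, and let $\vep>0$. There is $A$ with the following property. If $N\ge A$, if $f_1,\dots,f_k:\N\to\bd$ are multiplicative, and if $D(f_1,\chi(n)n^{it};N)\ge A$ for all $\chi$ of modulus at most $A$ and all $|t|\le N^A$, then
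$$\Big|\frac1N\sum_{n\le N}f_1(a_1n+b_1)\cdots f_k(a_kn+b_k)\Big|\le\vep .$$
In particular these averages tend to $0$ if $f_1$ is a fixed strongly aperiodic function.
\end{Th}

The last sentence is the corrected conjecture of~\cite{MRT}. It follows from the rest by using the definition at $N^A$ and Mertens' theorem. For $k=2$, Tao~\cite{Ta} proved the conjecture with logarithmic averages, and the ordinary averages were recently obtained in~\cite{O1}. For $k\geq3$, Tao and Teräväinen~\cite{TT1} treated almost all scales under an additional assumption on the product $f_1\cdots f_k$.

We derive Theorem~\ref{th:elliott} from the next statement, where nothing is assumed at large primes. Nilsequences are recalled in Section~\ref{sec:tools}.

\begin{Th}\label{th:inverse}
Let $k\ge2$, let $h_1,\dots,h_k$ be distinct integers, $c,\delta_0\in(0,1]$ and $B_0\ge2$. There is $K$ such that the following holds for $N\ge K$. Let $F_1,\dots,F_k:\N\to\bd$ satisfy
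$$F_i(pn)=f_i(p)F_i(n),\quad |f_i(p)|=1\qquad\bigl(n\ge1,\ p\text{ prime},\ B_0<p\le e^{\sqrt{\log N}}\bigr),$$
and assume that $\big|\sum_{N\le n<e^{\delta_0}N}\frac1n\prod_iF_i(n+h_i)\big|\ge c$. Then
$$\Big|\sum_{n\le Y}F_1(n)n^{i\tau}\psi(n)\Big|\ge Y/K$$
for some $Y$ with $(\log N)^{-K}\le Y/N\le(\log N)^K$, some $|\tau|\le N^K$ and some nilsequence $\psi$ of complexity at most $K$.
\end{Th}

One of our inputs is recent, and is available as a preprint.

\medskip\noindent\textbf{Zero-free half-plane} (\cite{O2}; see also \cite{Liu}). \emph{No Dirichlet $L$-function vanishes in $\Re s>7/8$.}\medskip

It is used only through the estimate~\eqref{eq:qrh}, in Sections~\ref{sec:end} and~\ref{sec:appl}.

\subsection{Orthogonality to deterministic sequences -- Sarnak's conjecture}
Sarnak~\cite{Sa} asked whether the Möbius function is orthogonal to all sequences observed in topological systems of zero entropy. The criterion of Kátai~\cite{Ka} and Bourgain--Sarnak--Ziegler~\cite{BSZ} gives this for uniquely ergodic systems with disjoint prime powers. In this way Bourgain~\cite{Bo} and El Abdalaoui, Lemańczyk and de la Rue~\cite{ALR} treated bounded rank-one constructions. Frantzikinakis and Host~\cite{FH2} treated all systems with countably many ergodic measures, with logarithmic averages. Theorem~\ref{th:elliott} requires no assumption on the system or on its model.

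\begin{Cor}\label{cor:sarnak}
Let $f:\N\to\bd$ be multiplicative and strongly aperiodic, for instance the Möbius function. If $(X,T)$ has zero topological entropy, then $\frac1N\sum_{n\le N}f(n)\varphi(T^nx)\to0$ for all $\varphi\in C(X)$ and $x\in X$.
\end{Cor}

\begin{Cor}\label{cor:real}
For all multiplicative $f_i:\N\to[-1,1]$, the averages in Theorem~\ref{th:elliott} converge.
\end{Cor}

The weak hypothesis of Theorem~\ref{th:inverse} also settles a conjecture of Erdős and Pomerance~\cite{EP}, in the general form due to De Koninck and Doyon~\cite{DKD}. Let $P^+(n)$ be the largest prime factor of $n$, and $\varrho$ the Dickman function.

\begin{Cor}\label{cor:dickman}
For $\alpha_1,\dots,\alpha_k\in(0,1]$, the set of $n$ with $P^+(n+i)\le n^{\alpha_i}$ for all $i$ has natural density $\prod_i\varrho(1/\alpha_i)$. Hence each ordering of $P^+(n+1),\dots,P^+(n+k)$ has density $1/k!$.
\end{Cor}

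\subsection{Outline of the paper}
Section~\ref{sec:tools} collects tools. In Section~\ref{sec:pred} we show that a correlation makes $F_1$ partly predictable from little information, on integers with many small divisors. We then square the entropy rate of the predictor again and again. In Section~\ref{sec:glue} the entropy is so small that the predictions made on the multiples of different primes can be glued into one function. Section~\ref{sec:nil} deduces that $F_1$, suitably weighted, correlates with nilsequences on intervals of length a large power of $\log N$. In Section~\ref{sec:paths} we propagate the relations between these nilsequences along paths of length about $\log N$, losing only a constant factor per step. Section~\ref{sec:end} proves Theorem~\ref{th:inverse}, and Section~\ref{sec:appl} contains the applications.

Several ideas come from earlier work. Comparing the multiples of two primes goes back to \cite{Ka,BSZ}. The independence between data of small entropy and residues modulo primes underlies Tao's entropy decrement~\cite{Ta}; see also~\cite{FH2}. Composite dilations are used in~\cite{O1}. Lemma~\ref{lem:pin}(i) is the pinning lemma~\cite{Mo,RT}. Section~\ref{sec:graph} follows Matomäki, Radziwiłł, Tao, Teräväinen and Ziegler~\cite{MRTTZ}. Propagating phase relations, and using zero-free regions as a source of expansion, are ideas of Walsh~\cite{Wa} for linear phases; see also Pilatte~\cite{Pi}. Lemma~\ref{lem:close} is a variant of Gallagher's larger sieve~\cite{Ga}.

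\section{Windows, weights and nilsequences}\label{sec:tools}

Until the end of Section~\ref{sec:end} we consider a sequence of counterexamples to Theorem~\ref{th:inverse}, with $K\to\infty$. Limits in $N$ are taken along a non-principal ultrafilter, so that a choice among boundedly many alternatives is independent of $N$. We write $F=F_1$, $f=f_1$, and extend each $f_i$ multiplicatively. Implied constants may depend on $k,h_i,c,\delta_0,B_0$.

\subsection{Windows and cells}
Given $\rho>0$, put
$$I_u:=\{x\in\N: u\le\log x<u+\rho\},\qquad x_u:=\lceil e^u\rceil,\qquad \av\Phi_u:=\frac1\rho\sum_{x\in I_u}\frac{\Phi(x)}x .$$
Then $\av{d\,\ind{d|x}\Phi(x/d)}_u=\av\Phi_{u-\log d}$. We speak of \emph{windows of length $H$ at scale $X$} when $\rho=H/X$ and $u$ is uniform in $[\log X,\log X+\delta_0]$. The symbol $\E$ averages over $u$ and over all other random choices. A function on $I_u$ is viewed as a function of the position $x-x_u$, and is extended by zero. The quantities $H$, $X/N$ and $N/X$ are always at most $(\log N)^{O(1)}$. We use three facts without comment.
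\begin{itemize}
\item For $H\geq1$, $\av\Phi_u$ is the plain mean of $\Phi$ on $I_u$, up to $O(\av{|\Phi|}_u/H)$.
\item The residues of $x_u$ modulo the primes $p\le\sqrt{\log N}$ are independent and uniform, up to a negligible error $O(N^{-1/2})$ in total variation.
\item If $|\Phi_u|$ is dominated by one of the weights below, changing $\log X$ by $\eta$ changes $\E\av{\Phi_u}_u$ by $O(\eta)$, up to a negligible error.
\end{itemize}

A \emph{cell} of \emph{width} $\eta\le1$ is the set $\cp$ of primes in an interval $[P,e^\eta P)$. Put
$$T_\cp\mu(x):=\E_{p\in\cp}\,p\,\ind{p|x}\,\mu(x/p),\qquad \omega_\cp:=T_\cp1 .$$
For periodic $\nu$, we denote by $\|\nu\|$ its quadratic mean.

\begin{Lemma}\label{lem:cell}
Let $\Lambda\ge1$ and let $b\ge\eta^{-2}$ be large. Choose an integer $m$ with $b\le\eta m\le e^\Lambda b$, with probability proportional to $1/m$. Let $\cp$ be the cell $\{\eta m\le\log p<\eta(m+1)\}$. Then $\|\omega_\cp\|^2\asymp m$ and
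$$\|\E_\cp\,\omega_\cp-1\|^2\le\sum_\cp\PP(\cp)^2\|\omega_\cp\|^2\ll1/\Lambda .$$
\end{Lemma}
\begin{proof}
By the prime number theorem, $|\cp|\asymp e^{\eta m}/m$. The $\omega_\cp$ are independent with mean $1$, and $\PP(\cp)\asymp1/(\Lambda m)$.
\end{proof}
We call this a \emph{random cell in the range $[b,e^\Lambda b]$}.

\begin{Lemma}\label{lem:sample}
Let $z$ have independent uniform residues, and let $\cx\subset\Z$ be a finite multiset. Let $\omega=\omega_{\cp_1}\cdots\omega_{\cp_r}$ with disjoint cells, and let $\nu\ge0$ have a period prime to these cells. Let $\cc$ consist of at most $e^S$ functions $\cx\to\bd$, where $S\geq1$; it may depend on the residues of $z$ outside the cells. If $\E_{p\in\cp_i}\PP_{x,x'\in\cx}(p\mid x-x')\le\delta^2$ for all $i$, then
$$\E\max_{c\in\cc}\big|\E_{x\in\cx}\,\nu(z+x)(\omega(z+x)-1)c(x)\big|\ll r\delta\sqrt S\,\|\nu\omega\| .$$
\end{Lemma}
\begin{proof}
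By telescoping we may take $r=1$, with the previous factors absorbed in $\nu$. Fix the residues outside $\cp$. The expression is the centred sum of the independent variables
$$X_p(c)=\frac p{|\cp|}\,\E_x\,\nu(z+x)\ind{p|z+x}c(x).$$
By symmetrization and the subgaussian maximal inequality, the expected maximum is $\ll(S\sum_p\E X_p(1)^2)^{1/2}$. Finally
$$\E X_p(1)^2\le p\,|\cp|^{-2}\|\nu\|^2\,\PP(p\mid x-x'),\qquad p/|\cp|\ll\|\omega_\cp\|^2.\qedhere$$
\end{proof}

\subsection{Entropy}
We write $\mathbf H$ for entropy and $\mathbf I$ for mutual information.

\begin{Lemma}\label{lem:pin}
\emph{(i)} Let $(Y_i)_{i\in I}$ be a finite family with $\mathbf H(Y_i|\Omega)\le S$, and let $T\in\N$. There is $J\subset I$, $|J|\le T$, with $\E_{i,i'}\mathbf I(Y_i;Y_{i'}|\Omega,(Y_j)_{j\in J})\le S/T$.

\emph{(ii)} Let $\cd$ be a discrete function of $u$, and $\cq$ a set of primes at most $\sqrt{\log N}$. Put $\varpi_q(y):=q\,\PP(q\text{ divides }x_u+y\,|\,\cd)$. Then
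$$\E\,\E_{q\in\cq}\E_{y\bmod q}|\varpi_q(y)-1|\ll\bigl((1+\mathbf H(\cd))/|\cq|\bigr)^{1/2}.$$
\end{Lemma}
\begin{proof}
(i) For independent uniform indices $i_1,\dots,i_T$, the chain rule gives
$$\sum_{s\le T}\mathbf I(Y_i;Y_{i_s}|\Omega,Y_{i_1},\dots,Y_{i_{s-1}})\le S.$$
Average over $i$, and fix a good choice of $s$ and $i_1,\dots,i_{s-1}$.

(ii) By independence, $\sum_q\mathbf I(x_u\bmod q;\cd)\le\mathbf H(\cd)+o(1)$. Apply Pinsker's inequality.
\end{proof}

\begin{Lemma}\label{lem:mom}
Given $\ell$ and $\vep$, there is $\delta>0$ with the following property. Let $\xi_0,\dots,\xi_{\ell-1}$ be $\bd$-valued random variables. Suppose that every moment of the $\xi_i,\bar\xi_i$ of order at most $2\ell$ in which some index occurs exactly once has modulus at most $\delta$. Then, for any family of at most $e^S$ vectors $c$ with $\E_{i<\ell}|c_i|^2\le1$, where $S\ge1$,
$$\E\max_c|\E_{i<\ell}\,\xi_ic_i|^2\ll S/\ell+\vep^2.$$
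\end{Lemma}
\begin{proof}
Assume $m=\lceil S\rceil\le\ell$, and expand $\E|\sum\xi_ic_i|^{2m}$. Let $\zeta_i$ be independent, equal to $2$ or $-1$ with probabilities $1/3$ and $2/3$. They are centred and all their higher moments are at least $1$. So the terms with no single index total at most $\E(\sum|c_i|\zeta_i)^{2m}\le(Cm\ell)^m$. The other terms total $O_\ell(\delta)$. Sum over $c$ and take $m$-th roots.
\end{proof}

\subsection{Nilsequences}
A \emph{nilsequence of complexity at most $K$} is a sequence $\Xi(g(n)\Gamma)$. Here $G/\Gamma$ is a filtered nilmanifold whose dimension, degree and rationality are at most $K$, the sequence $g$ is polynomial, and $\Xi$ has Lipschitz norm at most $K$; see~\cite{GT2}. Bounded complexity is preserved by products, Lipschitz operations, periodic factors of bounded period, and arbitrary substitutions $n\mapsto an+b$. We use the following facts.
\begin{itemize}
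\item[(N1)] On an interval of length $\ell\geq2$, the nilsequences of complexity at most $K$ have a uniform $\vep$-net of size $\ell^{O_{K,\vep}(1)}$. Indeed, $g$ can be taken with bounded Taylor coefficients, and it suffices to know them within $\ell^{-O(1)}$.
\item[(N2)] Given $s,\vep,\delta$, a function from an interval to $\bd$ is the sum of three bounded functions: a nilsequence $\psi$ of complexity $O_{s,\vep,\delta}(1)$ with $|\psi|\le2$, a function of $L^2$ norm at most $\vep$, and a function of Gowers $U^s$ norm at most $\delta$ \cite[Theorem~1.2]{GT2}, \cite{GTZ}.
\item[(N3)] A function of bounded $L^1$ norm which correlates with a nilsequence of bounded complexity has $U^s$ norm $\gg1$, for some bounded $s$ \cite[Corollary~11.6]{GT1}. (Polynomial nilsequences lift to linear ones~\cite{GTZ}.)
\end{itemize}

\begin{Lemma}\label{lem:approx}
Given $\ell,\vep,\eta,C$, there is $K$ with the following property. Let $\cb$ be a cell of width at least $\eta$. Let $\ca$ be $\{1\}$, or such a cell with $(\max\ca)^2\le\min\cb$. Assume that all these primes exceed $K$. Put $D=\min\ca\min\cb$, and let $\ell D\le Y\le CD$. For any $\bd$-valued $g$ on an interval of length $Y$, there is a nilsequence $\psi$ of complexity at most $K$, $|\psi|\le2$, such that for every family of vectors as in Lemma~\ref{lem:mom},
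$$\E_{a\in\ca,\,b\in\cb}\ \frac1Y\sum_y\max_c\big|\E_{i<\ell}\,(g-\psi)(y+iab)\,c_i\big|^2\ll S/\ell+\vep^2 .$$
Here $g-\psi$ is extended by zero outside the interval.
\end{Lemma}
\begin{proof}
Apply (N2). The $L^2$-small part is handled by Cauchy--Schwarz. Let $g_0$ be the uniform part. By Lemma~\ref{lem:mom} it suffices to make $\E_{a,b}\frac1Y\sum_y\prod_i\phi_i(y+iab)$ small, where the $\phi_i$ are bounded and one of them is $g_0$ or $\bar g_0$.

For each $s$, the von Mangoldt function is the sum of a bounded periodic function and of a function with arbitrarily small $U^s$ norm on long intervals \cite[Theorem~1.4]{TT2}. Fix $a$, insert this decomposition in the average over $b$, and apply the generalized von Neumann theorem on progressions of difference $a$ and length $\asymp B:=\ell\min\cb$. We are reduced to making $\E_a\|g_0\|_{U^s_{Q_a}}$ small. Here $s=s(\ell)$, $Q_a=a\cdot[-B,B]$, and $U^s_Q$ is the Gowers norm with differences in $Q$, in a cyclic group of order $\asymp Y$.

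For $\ca=\{1\}$ this is clear. Otherwise we use the Bessel inequality of Tao and Ziegler \cite[\S1.5]{TZ}: if
$$\E_{a,a'}\|g_0\|_{U^{2s-1}_{\sigma Q_a+\sigma Q_{a'}}}\le\sigma,$$
then $\E_a\|g_0\|_{U^s_{Q_a}}$ tends to $0$ with $\sigma$. For $a\ne a'$, the normalized multiset $\sigma Q_a+\sigma Q_{a'}$ has point masses $O_{\sigma,\ell,C}(1/Y)$. So its norm is $O_{\sigma,\ell,C}(\|g_0\|_{U^{2s}})$, by Cauchy--Schwarz.
\end{proof}
We always take $\psi$ in a fixed net given by (N1), as a function of $g$.

\begin{Lemma}\label{lem:unif}
Let $\mu=T_{\cp_1}\cdots T_{\cp_r}1$, with $r$ and the widths fixed. Suppose that the primes involved and the length $H$ lie between two fixed positive powers of $\log N$. Then $\E\av\mu^2\ll1$ and $\E\sup|\av{(\mu-1)\psi\ind J}|=o(1)$. The supremum is over intervals $J$ and nilsequences $\psi$ of any fixed complexity.
\end{Lemma}
\begin{proof}
Write $\mu=\E_d\,d\ind{d|x}$, and expand the mean of $\prod_{i\le m}\mu(x+n_i)$ for $|n_i|\ll H$. The terms in which all primes are distinct contribute $1+o(1)$. Each pattern of coincidences contributes at most $(\log\log N)^{O(1)}$.

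If the $n_i$ are distinct, a repeated prime $p$ either occurs twice in the same $d$, or is one of the $O(1)$ primes of the cells dividing some $n_i-n_j$. In both cases we gain a power of $\log N$, so the mean is $1+o(1)$. This gives the first bound, and $\E\|\mu-1\|_{U^s(I_u)}^{2^s}=o(1)$ for every $s$. Apply (N3), bounding $\ind J$ between Lipschitz functions.
\end{proof}

\section{Predictors of low entropy}\label{sec:pred}

\begin{Def}\em
A \emph{seed} consists of the following data.
\begin{itemize}
\item A length $H\geq100$, a number $S\ge\log H$, and a scale $X$.
\item A weight $\nu\ge0$ of mean in $[\frac12,1]$, such that $\nu(x)$ depends only on which primes of a set $\Sigma\subset[1,H^4]$ divide $x$. The data $H,S,X/N,\nu$ do not depend on $N$.
\item A family $\cc\ni0$ of at most $e^S$ $\bd$-valued sequences, called \emph{words}.
\item A \emph{predictor} $w(u;\cdot)\in\cc$ on each window $I_u$. We put $w=0$ when $u$ is outside its range.
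\end{itemize}
Its \emph{rate} is $t:=S\|\nu\|^2/H$. Its \emph{gain} is $\lim_N\E\av{\nu(|F|^2-|F-w|^2)}$. It is \emph{tame} if $\sum_{p\in\Sigma}\log p\le S$. It is \emph{$\vep$-saturated} if $\E\max_{c\in\cc}|\av{\nu(F-w)\bar c}|\le\vep$.
\end{Def}

Projecting a predictor onto $\bd$ can only increase its gain. So we have the following principle, for bounded $\phi$ and $s>0$:
\begin{equation}\label{eq:opt}
\begin{array}{l}\text{if the projections of $w\pm s\phi$ have gain at most that of $w$ plus $O(s^2)$,}\\ \text{then }\Re\E\av{\nu(F-w)\bar\phi}=O(s).\end{array}
\end{equation}

\begin{Prop}\label{prop:base}
There is $c_1>0$ such that, for every $A$, some tame seed has rate at most $(\log H)^{-A}$ and gain at least $c_1$.
\end{Prop}
\begin{proof}
Let $\theta$ be large in terms of $A$, and let $\eta$ be a small constant. In this proof $o(1)$ refers to $B\to\infty$, and $L=\log\log B$.

Let $a$ be a product of primes of $\Sigma=(B_0,B]$, each selected independently with probability $\theta/(p+\theta)$. Let $n$ be uniform modulo these primes, and let $T$ be the set of those dividing $an$. Given $T$, its elements divide $a$ independently with probability $\theta/(\theta+1)$.

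The \emph{class} of $a$ is the pair formed by its number $m$ of prime factors and by $\lfloor\eta^{-1}\log a\rfloor$. With probability $1-o(1)$ we have $\log a\le(\log B)^{3/2}$, $m\le L^2$ and $|T|-m\sim L$. Only $(\log B)^2$ classes are then possible. Hence, with probability $1-o(1)$, the class of $a$ has conditional probability at least $(\log B)^{-3}$ given $T$. Fix a class $\ca$ conditionally on which all this still holds with probability $1-o(1)$. On $\ca$, the law of $a$ is $1/(\sigma a)$, with $\sigma=\sum_{a\in\ca}1/a$.

Let $r(x)=\#\{a\in\ca:a|x\}$. Given $T$, all members of $\ca$ dividing $an$ have the same probability $(\frac\theta{\theta+1})^m(\theta+1)^{m-|T|}$. So there is $R\ge(\log B)^{\log\theta-4}$ such that $an$ lies, with probability $1-o(1)$, in
$$V:=\{x:R\le r(x)\le R(\log B)^4\}.$$
Put $\nu=r\ind V/\sigma$, $D=\min\ca$, $X=DN$ and $H=(DB)^3$. Then $\|\nu\|^2\le R(\log B)^4/\sigma$ and $\sigma H/R\gg B^3$. Every interval of length $O(H)$ contains $O(\sigma H/R)$ points of $V$, and $\av\nu_u\ll1$ for all $u$. For $x\in V$ put
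$$w_0(x):=\E_{a\in\ca,\,a|x}\ f_1(a)\prod_{i\ge2}f_i(a)\,(\ind V\bar F_i)\bigl(x+a(h_i-h_1)\bigr).$$
Substituting $x=a(n+h_1)$ shows that $|\E\av{\nu F\bar w_0}|\ge c/2$.

Round the values of the $F_i$ to a fixed fine net. Select each position $y=O(H)$ independently with probability $\tau=R^{-1/(2k)}$. In each factor of $w_0$ keep only the selected positions, with weight $1/\tau$. This estimator is unbiased. Each of its terms is independent of all but $O(1)$ others, so its variance is $O(\tau^{1-k}/R)=o(1)$. More than $\sqrt\tau\sigma H/R$ points of $V$ are selected with probability $O(\sqrt\tau)$, and on such windows we replace the estimator by $0$.

Fix a good selection and project onto $\bd$. We get a predictor with correlation at least $c/3$, and a constant multiple of it has gain $\gg c^2$. It is determined by $x_u$ modulo the primes of $\Sigma$ and by the selected rounded values. Thus we can take $S\ll B+\sqrt\tau\sigma H/R$, which gives $t\ll(\sqrt\tau+1/B)(\log B)^4$. As $\log H\ll(\log B)^{3/2}$, the result follows.
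\end{proof}

\subsection{Squaring the rate}
Fix $\vep>0$ and a seed, and put $L=\log\log H$. For $j\ge1$ let
$$\vep_j=\vep/j^2,\qquad r_j=\lceil2\log_2(1/\vep_j)\rceil,\qquad \eta_j=\vep_j/r_j,\qquad \Lambda_j=r_j/\vep_j^2 .$$
At stage $j$ we use $r_j$ successive ranges $[b,e^{\Lambda_j}b]$. Each $b$ equals $\eta_j^{-2}$ plus $30$ times the sum of $\log H$ and of the upper ends of all earlier ranges. In each range we choose independently a random cell of width $\eta_j$. These $r_j$ cells form the \emph{shape} of stage $j$.

Let $\ce_j$ be the set of products of one prime from each of them, and $\omega_j$ the product of their weights. Put
$$\mathbf E_j=\ce_1\cdots\ce_j,\qquad \nu_j=\nu\omega_1\cdots\omega_j,\qquad H_j/H=X_j/X=\min\mathbf E_j .$$
The primes of stage $j$ exceed $H_{j-1}^{20}$, and
\begin{equation}\label{eq:growth}
\log\log H_j\ll_\vep j^6+L,\qquad\log\|\omega_j\|\ll_\vep j^7L .
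\end{equation}
Let $\Omega_j(u)$ list the residues of $x_u$ modulo the primes of $\Sigma$ and of the first $j$ shapes.

\begin{Prop}\label{prop:square}
Given $\vep$, let $A$ be large. Consider an $\vep$-saturated seed of rate at most $(\log H)^{-A}$. As long as the primes used are at most $\sqrt{\log N}$, there are data $Y_j(u)$ and functions $w_j(u,e;\cdot)$ on $I_{u-\log e}$, for $u$ at scale $X_j$ and $e\in\mathbf E_j$, with the following properties. They depend only on the first $j$ shapes.
\begin{itemize}
\item[(i)] $Y_j(u)$ includes $\Omega_j(u)$ and $|I_u|$. Given $\Omega_j(u)$, it takes at most $e^{S_j}$ values.
\item[(ii)] $w_j(u,e;\cdot)$ is a convex combination of words, determined by $e$ and $Y_j(u)$.
\item[(iii)] $t_j:=S_j\|\nu_j\|^2/H_j\le\exp(-2^j)$.
\item[(iv)] $\E\av{\nu|w_j-w|^2}_{u-\log e}\ll\vep$, on average over $u$, $e$ and the shapes.
\end{itemize}
\end{Prop}
\begin{proof}
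Note that $A\to\infty$ forces $H\to\infty$. Take $w_0=w$, and let $Y_0$ consist of $\Omega_0$, $|I_u|$ and the word, so that $S_0\le4S$. Outside the range of $u$ we always put $w_j=0$.

Assume that level $j-1$ is constructed, and write $\ce=\ce_j$. For $e'\in\ce$ put $Y^{e'}=Y_{j-1}(u-\log e')$. Apply Lemma~\ref{lem:pin}(i) to these variables, with $\Omega=(\Omega_j(u),|I_u|)$ and
$$T=\lceil\vep_j^{-4}\|\omega_j\|^2\,t_{j-1}|\ce|\rceil .$$
Let $Y_j$ consist of $\Omega$ and of the selected $Y^{e'}$. Define
$$w_j(u,e'e;\cdot):=\E\bigl[w_{j-1}(u-\log e',e;\cdot)\,\big|\,Y_j\bigr].$$
We can take $S_j\ll TS_{j-1}$, whence $t_j\ll\vep_j^{-4}\|\omega_j\|^4t_{j-1}^2$. By~\eqref{eq:growth} and induction, $\log(1/t_j)\ge2^{j-1}AL$. This gives (i)--(iii).

By Jensen's inequality, $\E\av{\nu|w_j|^2}$ exceeds $\E\av{\nu|w_{j-1}|^2}$ by at most $O(\vep_j)$. We claim that, on average over the $j$-th shape, $\E\av{\nu F\bar w_j}$ differs from $\E\av{\nu F\bar w_{j-1}}$ by $O(\vep_j)$. This implies (iv). Indeed, saturation gives $\E\av{\nu(F-w)\ov{(w_j-w)}}=O(\vep)$. Hence $\E\av{\nu w\ov{(w_j-w)}}=O(\vep)$, and we expand the square.

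To prove the claim, let $\tilde w(u;x)$ be the mean of $f(e)w_{j-1}(u,e;x/e)$ over the divisors $e\in\mathbf E_{j-1}$ of $x$, weighted by $e$. Given $\Omega_{j-1}(u)$, this function belongs to a list $\cc'$ of size $e^{S_{j-1}}$. Put $c_{e'}=\tilde w(u-\log e';\cdot)-\E[\tilde w(u-\log e';\cdot)|Y_j]$. We must bound
$$\Delta:=\E\av{\nu_{j-1}F\bar c_{e'}}_{u-\log e'} .$$

\emph{Step 1: inserting $\omega_j$.} Write $\omega_s$ for the weight of the shape $s$. We show that
\begin{equation}\label{eq:elliott}
\E_s\E\max_{c\in\cc'}|\av{\nu_{j-1}F(\omega_s-1)\bar c}|\ll\vep_j .
\end{equation}
Let $c_s$ be the maximizer. By Cauchy--Schwarz, the square of the left side is at most
$$\E_{s,s'}\E\,|\av{\nu_{j-1}(\omega_s-1)(\omega_{s'}-1)\bar c_sc_{s'}}| .$$
If $s,s'$ have no common cell, apply Lemma~\ref{lem:sample} to $\omega_s\omega_{s'}$, $\omega_s$ and $\omega_{s'}$, with $\delta^2\ll1/H_{j-1}$. The term is $\ll r_j\sqrt{t_{j-1}}\|\omega_s\|\|\omega_{s'}\|\le\vep_j^2$. Otherwise the term is at most $4\prod\|\omega_\cp\|^2$, the product being over the common cells. By Lemma~\ref{lem:cell} such pairs contribute $O(r_j/\Lambda_j)$. This proves~\eqref{eq:elliott}.

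Now $c_{e'}$ is a difference of two points of the convex hull of $\cc'$. So, up to $O(\vep_j)$ on average, we may replace $\Delta$ by
$$\Delta':=\E\av{\nu_{j-1}F\omega_j\bar c_{e'}}_{u-\log e'}=\E_{u,\,e',e''\in\ce}\av{\nu_{j-1}(y)F(y)f(e'')\bar c_{e'}(e''y)}_{u-\log e'e''}.$$

\emph{Step 2: exchanging primes.} For $J\subset\{1,\dots,r_j\}$, exchange the primes of $e'$ and $e''$ in the cells indexed by $J$. This preserves $e'e''$ and the law of the pair. Average over $J$ and apply Cauchy--Schwarz in $y$. We get $|\Delta'|^2\ll2^{-r_j}+\max_{J\ne\emptyset}|\Delta_J|$, where
$$\Delta_J=\E\sum_{e',\tilde e}f(\tilde e)\ov{f(e')}\sum_{x\in I_u}W(e',\tilde e,x)\,\bar c_{e'}(x/e')\,c_{\tilde e}(x/\tilde e).$$
Here $\tilde e\in\ce$ agrees with $e'$ outside $J$. The weights $W\ge0$ are determined by $\Omega$, up to a factor $1+O(1/H_j)$. Let $b$ be the $J$-part of $\tilde e$, and $\ce_J$ the set of such parts. Let $\omega'$ be the product of the weights of the cells outside $J$. Then
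$$W(e',\tilde e):=\sum_xW(e',\tilde e,x)=\frac{\av{\nu_{j-1}\omega'\,b\ind{b|\cdot}}_{u-\log e'}}{|\ce||\ce_J|}.$$
This window contains at most one multiple of $b$. Therefore
$$\E\sum_{e',\tilde e}W(e',\tilde e)^2\ll\frac{\|\nu_{j-1}\omega_j\|^2}{|\ce|H_{j-1}}.$$
Given $Y_j$, the mean of $\bar c_{e'}(x/e')c_{\tilde e}(x/\tilde e)$ is a covariance. By Pinsker's inequality, its square is $O(1)$ times the conditional mutual information of $Y^{e'}$ and $Y^{\tilde e}$. So Cauchy--Schwarz and the choice of $T$ give
$$|\Delta_J|^2\ll\frac{\|\nu_{j-1}\omega_j\|^2}{|\ce|H_{j-1}}\cdot\frac{|\ce|^2S_{j-1}}T+H_j^{-2}\ll\vep_j^4 .$$
Thus $\Delta'\ll\vep_j$, and the claim follows.
\end{proof}

\section{A gluing theorem for predictors}\label{sec:glue}

\begin{Th}\label{th:glue}
Let $\kappa\in(0,1)$ and let $\vep$ be small in terms of $\kappa$. Consider a seed as in Proposition~\ref{prop:square}, with $\Re\E\av{\nu F\bar w}\ge\kappa$. Let $P\le\sqrt{\log N}$ be large in terms of the seed. Then there are a level $j$, shapes, and a cell $\cq$ of width $\vep$ with $Q=\min\cq\in[P^{c(\vep)},P]$. There are also functions $g$ on the windows $I_{U-\log e}$, for $U$ at scale $X_jQ$ and $e\in\mathbf E_j$, such that:
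\begin{itemize}
\item[(a)] $g=\E_{q\in\cq}c_q$, where $c_q$, read along any residue class modulo $q$ in the window, is $f(q)$ times a convex combination of words;
\item[(b)] $\E\av{\nu|g|^2}\ge\kappa^4/20$;
\item[(c)] if $\psi$ is determined by $g$ and $|\psi|\le2$, then
$$\E\av{\nu\bar\psi\,q\ind{q|x}f(q)w(x/q)}=\E\av{\nu\bar\psi g}+O(\vep^{1/4});$$
\item[(d)] $\E\av{\nu|w_j-w|}\le\vep^{1/4}$ and $H_j\le Q^{1/10}$, and $t_j$ is smaller than any fixed power of $1/\log P$ as $P\to\infty$.
\end{itemize}
\end{Th}
\begin{proof}
Constants may depend on $\kappa$. Put $R=\lceil4/\kappa^2\rceil$, $j_0=0$, $j_1=\lceil(\log\log P)^{7^{-R-2}}\rceil$, and $j_{l+1}=j_l^7$ for $1\le l<R$. By~\eqref{eq:growth} and Proposition~\ref{prop:square},
\begin{equation}\label{eq:levels}
H_{j_R}=P^{o(1)},\quad\|\nu_{j_R}\|^4\le\log P,\quad t_{j_{l+1}}\le H_{j_l}^{-2},
\end{equation}
and each $t_{j_l}$, $l\ge1$, is smaller than any power of $1/\log P$.

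\emph{Step 1: two kinds of multipliers agree.} Choose the shapes at random. Choose also a random cell of width $\vep$ and index $m$, in the range with $\Lambda=\vep^{-2}$ and upper end $\log P-1$. Let $\cq_l$ be the cell of index
$$m-\sum_{i\le l}\lfloor\vep^{-1}\log(H_{j_i}/H_{j_{i-1}})\rfloor .$$
Given the shapes, the law of $\cq_l$ is within $o(1)$ of that of the random cell. Choose $e\in\mathbf E_{j_R}$ at random, and let $e_l$ be its part in $\mathbf E_{j_l}$. For $v$ at scale $X\exp(-\vep m)$ and $y\in I_v$ put
$$V_l(y):=\E_{q\in\cq_l}\ov{f(qe_l)}\,w(v+\log qe_l;\,qe_ly).$$
Up to $O(\vep)$, $\E\av{\nu F\bar V_l}$ equals $\E\av{\nu_{j_l}\omega_{\cq_l}F\bar w}$. By Lemma~\ref{lem:cell}, averaging over the cells removes their weights, with total error $O(\vep)$. So $\Re\E\av{\nu F\bar V_l}\ge\kappa-O(\vep)$ for all $l$. By Cauchy--Schwarz, $\Re\E\av{\nu V_l\bar V_{l'}}\ge\kappa^2/2$ for some $l<l'$.

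Write $j=j_l$, $j'=j_{l'}$, $\cq=\cq_l$, $\cq'=\cq_{l'}$ and $e'=e_{l'}/e_l$. The change of variable $y\mapsto e_ly$ produces the weight $\omega_1\cdots\omega_j$. The other random cells are independent of the first $j$ shapes up to $o(1)$, so this weight averages out again. Thus, at scale $X/Q$,
\begin{equation}\label{eq:cross}
\Re\E\av{\nu(y)\,\ov{f(q)w(q'e'y)}\,f(q'e')w(qy)}\ge\kappa^2/2-O(\vep),\qquad q\in\cq,\ q'\in\cq'.
\end{equation}
Take a new $e\in\mathbf E_j$, and put $x=qq'e'y\in I_{U-\log e}$. Define
\begin{align*}
W_q(x)&:=f(q)\,w_j(U-\log q,e;\,x/q),\\
Z(x)&:=\E_{q',e'}\,q'e'\ind{q'e'|x}\,f(q'e')\,w_{j'}(U-\log q',e'e;\,x/q'e').
\end{align*}
Then $|Z|\le\omega':=\omega_{\cq'}\omega_{j+1}\cdots\omega_{j'}$.

In~\eqref{eq:cross}, replace the first $w$ by $w_j$ and the second by $w_{j'}$. The errors are at most $\E\av{\nu\omega'|w_j-w|}$ and $\E\av{\nu\omega_\cq|w_{j'}-w|}$, up to $O(\vep)$. The extra weights average out as before, so both errors are $O(\sqrt\vep)$ by Proposition~\ref{prop:square}(iv). We can therefore fix all the cells so that (d) holds and
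\begin{equation}\label{eq:cross2}
\Re\E\av{\nu\,q\ind{q|x}\ov{W_q}\,Z}_{U-\log e}\ge\kappa^2/3 .
\end{equation}

\emph{Step 2: forgetting the residues modulo $q$.} Let $\cd(U)$ consist of $|I_U|$, of $\Omega_{j'}(U)$, and of $x_U\bmod q'$ and $Y_{j'}(U-\log q')$ for all $q'\in\cq'$. It determines $Z$. We have $|\cq'|\ll|\cq|H_j/H_{j'}$, $S_{j'}\ll t_{j'}H_{j'}$ and $\log P\le1/t_j\ll H_j$. So by~\eqref{eq:levels},
$$\mathbf H(\cd)\ll|\cq'|(S_{j'}+\log P)\ll|\cq|/H_j\ll|\cq|t_j .$$
At the position $y$ of $I_U$, with $x=(x_U+y)/e$, define
$$c_q(x):=\E[W_q(x)\,|\,\cd,\ q\text{ divides }x_U+y],$$
or $0$ if this event is null. Put $g=\E_qc_q$. Then (a) holds.

If $\psi$ is determined by $(\cd,e)$, conditioning on $\cd$ replaces $q\ind{q|x}W_q\bar\psi$ by $\varpi_qc_q\bar\psi$. Suppose that $|\psi|\le2$ or $|\psi|\le\omega'$. By Cauchy--Schwarz and Lemma~\ref{lem:pin}(ii), replacing $\varpi_q$ by $1$ costs at most
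$$2\,\E\av{\nu_j(1+\omega')|\varpi_q-1|}_U\ll t_j^{1/4}\|\nu_j\omega'\|=o(1).$$
Together with (d), this gives (c). Applied to~\eqref{eq:cross2}, it gives $\Re\E\av{\nu\bar gZ}\ge\kappa^2/4$. Hence $\E\av{\nu\omega'|g|^2}\ge\kappa^4/17$.

\emph{Step 3: removing $\omega'$.} We have
$$\E\av{\nu(\omega'-1)|g|^2}_{U-\log e}=\E_{q,\tilde q}\,\E\av{\nu_j(\omega'-1)\Phi}_U,$$
where $\Phi(x)$ is the mean of $(c_q\bar c_{\tilde q})(x/e)$ over $e|x$, weighted by $e$. The terms $q=\tilde q$ are negligible. For the others, average the sum over its translates by the grid
$$\cx=\{aq+b\tilde q:0\le a,b<h\},\qquad h=\lfloor H_j\rfloor .$$
Along a line of direction $q$, the array of the functions $c_q$, indexed by $e$, is a convex combination of at most $e^{S_j}+1$ arrays. Their list depends on $U$ only through $\Omega_j(U)$. The same holds for $\tilde q$. So on each translate of $\cx$, the function $\Phi$ lies in the convex hull of $\exp(O(hS_j))$ functions, whose list does not depend on the residues modulo the cells of $\omega'$.

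Each of these cells has more than $h^2\log P$ elements, and a non-zero difference of points of $\cx$ has $O(\log P)$ prime factors. Hence Lemma~\ref{lem:sample} applies with $\delta\ll1/h$. It bounds our expression by
$$O\bigl(\log P\sqrt{S_j/h}\,\|\nu_j\omega'\|\bigr)=O\bigl((\log P)^3\sqrt{t_j}\bigr)=o(1).$$
This proves (b).
\end{proof}

\section{Correlation with nilsequences on short windows}\label{sec:nil}

We say that a weight $\mu$ is \emph{$K$-biased}, for given length and scale, if $\Re\E\av{F\mu\bar\psi_u}_u\ge1/K$ for some $\bd$-valued nilsequences $\psi_u$ of complexity at most $K$. We apply Theorem~\ref{th:glue} twice: first with $P$ bounded, then with $P=\sqrt{\log N}$.

\begin{Prop}\label{prop:round0}
There are $K$ and $\eta$ such that, for arbitrarily large $Q$ independent of $N$, some cell $\cq$ of width $\eta$ with $\min\cq=Q$ has $\omega_\cq$ $K$-biased. The length is $Q^{1/3}$, and the scale is a constant multiple of $N$.
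\end{Prop}
\begin{proof}
Let $\gamma_A$ be the supremum of the gains of tame seeds with rate at most $(\log H)^{-A}$. It decreases to a limit $\gamma\ge c_1$. Fix a small $\vep$, and a large $A$ with $\gamma_{A-1}\le\gamma+\vep^2$. Take a seed with exponent $A$ and gain at least $\gamma-\vep^2$. Adding a multiple of a word to $w$ multiplies the rate by $O(1)$. So by~\eqref{eq:opt} the seed is $O(\vep)$-saturated. Apply Theorem~\ref{th:glue} with $\kappa=c_1/3$ and a large fixed $P$.

Apply Lemma~\ref{lem:approx} to $g$, with $\ca=\{1\}$, $\cb=\cq$, $\ell=\lfloor H/2\rfloor$ and accuracy $\vep/\|\nu\|$. The complexity of $\psi$ does not depend on $P$. Along a progression of difference $q$, the weight $\nu$ is one of at most $e^S$ translates of itself, because the seed is tame. By (a), the restrictions of $\nu c_q$ to such progressions of length $\ell$ lie in the convex hull of $e^{O(S)}$ vectors. Averaging over these progressions and using Cauchy--Schwarz, we get
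$$\E\av{\nu g\ov{(g-\psi)}}\ll\sqrt t+\vep\ll\vep .$$
Put $\phi(y)=\ov{f(q)}\psi(qy)$. By (b) and (c), $\Re\E\av{\nu w\bar\phi}\ge\kappa^4/25$.

We now form a new tame seed, with weight $\nu_j\omega_\cq$, length $H_jQ$ and scale $X_jQ$. Its predictor at $x$ is obtained by averaging $f(qe)(w_j\pm\vep^{1/8}\phi)(x/qe)$ over the pairs with $qe|x$, weighted by $qe$, and projecting onto $\bd$. It is determined by the residues of $x_U$, the $Y_j(U-\log q)$, and one $\psi$ for each $e$. So we can take entropy $O(QS_j)$, and the rate is $O_\vep(t_j\log P)$. By (d), this is at most $(\log H_jQ)^{-A}$ for large $P$. The new gain is therefore at most $\gamma+\vep^2$.

By convexity and (d), the argument of~\eqref{eq:opt} gives $\Re\E\av{\nu(F-w)\bar\phi}=O(\vep^{1/8})$. Thus
\begin{equation}\label{eq:biased}
\Re\E\av{F\nu\omega_\cq\bar\psi}_{U-\log e}\ge\kappa^4/30 .
\end{equation}
Fix $e$, absorb the periodic function $\nu$ into $\psi$, and cut the windows into shorter ones. The resulting $K$ does not depend on $P$.
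\end{proof}

\begin{Prop}\label{prop:round1}
There are $K,\eta,c'>0$ and a cell $\cq$ of width $\eta$, with $(\log N)^{c'}\le Q=\min\cq\le\sqrt{\log N}$, such that $\omega_\cq$ is $K$-biased for a length $\asymp Q$.
\end{Prop}
\begin{proof}
Let $\cq_0$ run over the cells of Proposition~\ref{prop:round0}, with $Q_0=\min\cq_0\to\infty$, $H=Q_0^{1/3}$ and $\nu=\omega_{\cq_0}$. Let $\gamma(K)$ be the upper limit, as $Q_0\to\infty$, of the best gain of predictors made of $\bd$-valued nilsequences of complexity at most $K$. Put $\gamma=\sup_K\gamma(K)>0$ and $\kappa=\gamma/3$.

Fix a small $\vep$. Choose $K$ and, for infinitely many $Q_0$, a predictor $w$ of gain at least $\gamma-\vep^2$ taking its values in a net given by (N1). The rate is $O_{K,\vep}(H^{-1}\log^2H)$. By~\eqref{eq:opt}, for each fixed $K'$ and all large $Q_0$,
\begin{equation}\label{eq:nilsat}
\E\sup_\phi|\av{\nu(F-w)\bar\phi}|\ll\vep,
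\end{equation}
the supremum being over nilsequences of complexity at most $K'$ with $|\phi|\le2$. Apply Theorem~\ref{th:glue} with $P=\sqrt{\log N}$.

Take $\ell$ large in terms of $K$ and $\vep$. Apply Lemma~\ref{lem:approx} to $g$, with $\cb=\cq$ and with $\ca$ the cell of width $1$ starting at $H/10\ell$. The complexity $K'$ of $\psi$ does not depend on $Q_0$. Along progressions of difference $aq$, the function $c_q$ is a convex combination of truncated nilsequences of complexity at most $K$. By (N1), $\E\av{g\ov{(g-\psi)}}\ll\vep$.

To insert $\nu$ in this estimate, we repeat Step~3 of Theorem~\ref{th:glue}, with $h=\lfloor H\rfloor$ and the function $c_q\ov{(c_{\tilde q}-\psi)}$. By (N1), on the grid it is within $O(\vep)$ of the convex hull of $\exp(O_{K',\vep}(h\log h))$ bounded functions. For $p\in\cq_0$ and $0<|a|+|b|<2h$, we have $\PP_{q,\tilde q}(p\mid aq+b\tilde q)\ll1/p$, by the prime number theorem in progressions. So $\delta^2\ll h^{-2}$ on average, and Lemma~\ref{lem:sample} gives
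$$\E\av{(\nu-1)g\ov{(g-\psi)}}\ll\vep+O_{K',\vep}(H^{-1/2}\log H).$$
Fix $Q_0$ large. Then (b), (c) and~\eqref{eq:nilsat} give~\eqref{eq:biased}. Fix $e$ and absorb $\nu$ into $\psi$.
\end{proof}

\begin{Prop}\label{prop:long}
There are a cell $\cp$ of width $1$, with $(\log N)^{100}\le P=\min\cp\le(\log N)^{O(1)}$, and a weight $\mu'$ as in Lemma~\ref{lem:unif}, such that $\mu=T_\cp\mu'$ is $O(1)$-biased for a length $H\ge P^{100}$.
\end{Prop}
\begin{proof}
By Proposition~\ref{prop:round1} and Lemma~\ref{lem:cell}, we can choose $\cp$, and a cell $\mathcal R$ with $R=\min\mathcal R$ between a fixed power of $Q$ and $Q^{1/20}$, such that $T_\cp T_{\mathcal R}T_\cq1$ is $O(1)$-biased. It suffices to apply the following claim a bounded number of times.

\emph{If $\mu=T_{\mathcal R}\mu_0$ is $O(1)$-biased at length $H\ge R^{10}$ and scale $X$, then, after $\mathcal R$ is replaced by a subcell of fixed width, $T_{\mathcal R}\mu$ is $O(1)$-biased at length $HR$ and scale $XR$.}

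The operator $T_{\mathcal R}$ is an average of those of its subcells. So we may assume that the width $\vep$ of $\mathcal R$ is as small as we like in terms of the bias. As in the previous proof, choose a predictor $w$ of nearly maximal gain among nilsequences. It has some complexity $K$, it takes values in a net, it satisfies~\eqref{eq:nilsat} with $\nu=\mu$ for every $K'$, and $\Re\E\av{\mu F\bar w}\ge\kappa$ with $\kappa$ independent of $\vep$. By Cauchy--Schwarz at scale $X/R$,
$$\E\av{\mu_0(y)\,|\E_{p\in\mathcal R}\ov{f(p)}w(py)|^2}\ge\kappa^2-O(\vep).$$
Remove $\mu_0$ by Lemma~\ref{lem:unif}, and discard the diagonal. With $\xi_p(x)=p\ind{p|x}f(p)w(x/p)$, we get $\Re\E_{p\ne q}\E\av{\xi_p\bar\xi_q}_U\ge\kappa^2-O(\vep)$ at scale $XR$.

Let $Y_p$ consist of $x_U\bmod p$ and of the word $w(U-\log p;\cdot)$. Its entropy is $O(\log R)$. Lemma~\ref{lem:pin}(i), with $\Omega=|I_U|$ and $T=\lceil\sqrt R\rceil$, yields data $\cd$ of entropy $O(\sqrt R\log R)$. Given $\cd$, the mean mutual information of $Y_p$ and $Y_q$ is $o(1)$.

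The mean of $\xi_p\bar\xi_q$ on $I_U$ is a bounded function of $(\Omega,Y_p,Y_q)$. So we may replace $\xi_p$ and $\xi_q$ by their conditional expectations $\varpi_pc_p$ and $\varpi_qc_q$, where $c_p$ is defined as in Step~2 of Theorem~\ref{th:glue}. By Lemma~\ref{lem:pin}(ii) and the Chinese remainder theorem, we may drop $\varpi_p$ and $\varpi_q$. Hence $g=\E_pc_p$ satisfies $\E\av{|g|^2}\ge\kappa^2/2$.

Apply Lemma~\ref{lem:approx} with $\ca=\mathcal R$, and with $\cb$ the cell of width $1$ starting at $H/10\ell$. As before, we get nilsequences $\psi$, determined by $\cd$, with $\Re\E\av{g\bar\psi}\ge\kappa^2/3$. By Lemma~\ref{lem:pin}(ii), the same holds up to $o(1)$ for
$$\E\av{\xi_p\bar\psi}_U=\E\av{f(p)w(y)\bar\psi(py)}_{U-\log p}.$$
Insert $\mu(y)$ by Lemma~\ref{lem:unif}, and replace $w$ by $F$ using~\eqref{eq:nilsat}. This gives $\Re\E\av{F\,T_{\mathcal R}\mu\,\bar\psi}\ge\kappa^2/4$.
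\end{proof}

\section{Phase relations along long paths}\label{sec:paths}

From now on $\cp,P,\mu,\mu',X$ are given by Proposition~\ref{prop:long}, and $\pi:=|\cp|$. We may shorten the windows by a bounded factor. For $v\in\Z$ we write $J_v=I_{v\rho}$.

\subsection{The graph of phase relations}\label{sec:graph}
Let $G/\Gamma$ be a nilmanifold with lower central series $(G^{(j)})$, and let $D$ be a degree. Denote by $\cg$ the group of polynomial maps $\R\to G$ adapted to the filtration $G_i=G^{(\lceil i/D\rceil)}$. It is invariant under the automorphisms of $G$ and under $g\mapsto g^a:=g(a\,\cdot)$. The subgroup $\cl=\{\gamma:\gamma(\Z)\subset\Gamma\}$ is a lattice in $\cg$. Coefficients, heights and sizes refer to $\log g$ in a rational basis adapted to $(G^{(j)})$. The metric on $G$ is right-invariant.

\begin{Prop}\label{prop:graph}
There are $G/\Gamma$, $D$, a Lipschitz function $\Xi$ and $\kappa>0$, all independent of $N$, with the following properties. There is a set of integers $v$ with $v\rho=\log X+O(1)$, called \emph{vertices}. Each vertex has an element $g_v\in\cg$ with bounded coefficients such that
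$$|\av{F\mu\,\bar\Xi(g_v\Gamma)}_{v\rho}|\ge\kappa,\qquad\sup_J|\av{(\mu-1)\ind J}_{v\rho}|=o(1).$$
There are integers $n_p=\rho^{-1}\log p+O(1)$, and $\gg\pi^2/\rho$ \emph{edges}. An edge has a \emph{down prime} $q$ and an \emph{up prime} $p\neq q$ in $\cp$, goes from a vertex $x$ to the vertex $y=x-n_q+n_p$, and carries a relation
\begin{equation}\label{eq:edge}
g_y(pn)=\epsilon(pn)\,g_x(qn)\,\gamma_0(n),\qquad\gamma_0\in\cl,\quad\epsilon\in\cg\text{ bounded on }J_y .
\end{equation}
The reverse of an edge is an edge, with the inverse relation.
\end{Prop}
\begin{proof}
\emph{The nilmanifold.} By Lemma~\ref{lem:unif} and the pigeonhole principle, $F\mu$ correlates with $e^{2\pi i\beta x}\Xi(g_v(x)\Gamma)$ on $\gg1/\rho$ windows $J_v$, for some fixed $G/\Gamma$, $\Xi$ and $\beta\in\Q$. Take $\dim G$ minimal, allowing the windows to be shortened by a bounded factor.

By Fourier expansion, $\Xi$ transforms by a character of the centre. By minimality, either $G$ is trivial, or the centre is one-dimensional and this character is non-trivial. If $G$ is abelian, we simply take $G=\R$ and $\Xi(t)=e^{2\pi it}$, and absorb $\beta$ into $g_v$.

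Suppose that $G$ is not abelian. After discarding $o(1/\rho)$ windows we have, uniformly in $v$:
\begin{itemize}
\item[(E)] for each fixed non-trivial horizontal character $\theta$, the smoothness norm of $\theta\circ g_v$ on $J_v$ tends to infinity.
\end{itemize}
Otherwise, on $\gg1/\rho$ windows, $g_v=\epsilon g'\gamma$ with $\epsilon$ smooth, $\gamma$ rational of bounded height, and $g'$ in a proper rational subgroup \cite[Proposition~9.2]{GT3}. Freezing $\epsilon$ on shorter windows and $\gamma$ on residue classes would lower the dimension. We absorb $\beta$ into the centre, which does not affect (E). Multiplying $g_v$ by an element of $\cl$ bounds its coefficients.

Property (E) passes to $g_v^p$ on $J_v/p$, for all but $o(\pi)$ primes $p$. Indeed, suppose that $\theta\circ g_v$ is the sum of a polynomial bounded on $J_v$ and of one which is integral on $p\Z$, and likewise for $p'\neq p$. The difference of the two bounded parts is integral on $pp'\Z$, hence constant. The second parts are then integral on $p\Z\cup p'\Z$, hence on $\Z$. For a fixed bound, this contradicts (E).

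\emph{Correlated sequences.} Suppose that $\Xi(g\Gamma)$ and $\Xi(g'\Gamma)$ correlate on a long interval, and that $g,g'$ satisfy (E) if $G$ is not abelian. We claim that
\begin{equation}\label{eq:rel}
g=\epsilon\,\varphi(g')\,\gamma,
\end{equation}
where $\epsilon$ is bounded on the interval, $\varphi$ belongs to a fixed finite set of automorphisms, and $\gamma(\Z)$ lies in a fixed lattice containing $\Gamma$. For $G=\R$ this is Weyl's inequality.

Otherwise we use the factorization theorem \cite[Theorem~1.19]{GT3}. For any $A$, it writes $(g,g')$ as a product of an $M$-smooth sequence, a totally $M^{-A}$-equidistributed sequence in an $M$-rational subgroup $L\le G\times G$, and an $M$-rational sequence, with $M$ large but bounded. By (E), both projections of $L$ are onto. So $L\cap(G\times1)$ is connected and normal in $G\times 1$, and contains the centre if it is not trivial. In that case, freezing the smooth and rational parts shows that the correlation is small, for large $A$. The same holds for $L\cap(1\times G)$. Thus $L$ is the graph of an automorphism of bounded height, which gives~\eqref{eq:rel}.

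\emph{The edges.} As $\mu=T_\cp\mu'$, the function $F\mu'$ correlates with $\Xi(g_v^p\Gamma)$ on $J_v/p$, for $\gg\pi/\rho$ pairs $(v,p)$. Here we discard the windows where Lemma~\ref{lem:unif} fails for $\mu'$; their total weight is negligible. The interval $J_v/p$ meets two windows, and keeping one of them defines $n_p$. So $\gg1/\rho$ windows $J_{v'}$ receive $\gg\pi$ such sequences each.

By Cauchy--Schwarz and Lemma~\ref{lem:unif}, in such a window one of these sequences correlates with $\gg\pi$ others, on subintervals of length $\gg|J_{v'}|$. Apply~\eqref{eq:rel}. There are $O(1)$ possibilities for $\varphi$ and for the coset $\gamma\cl$. Any two sequences with the same $\varphi$ and the same coset satisfy~\eqref{eq:edge}.
\end{proof}

\subsection{Transport}
Composing the relations along a path $W$ from $x$ to $y$, of length $n\le P^{1/10}$, gives
$$g_y=\epsilon\,g_x^a\,\gamma .$$
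Here $a$ is the product of the ratios $q/p$. We have $\gamma^m\in\cl$, where $m$ is the product of the up primes. The sequence $\epsilon$ has size $O(n^{O(1)})$ on $J_y$, because the rescaled windows of the path are within $O(n)$ window lengths of each other. The \emph{transport} along $W$ is
$$\Theta_W(c):=\gamma^{-1}c^a .$$
It is compatible with the concatenation and reversal of paths, and with right multiplication by constants.

For $r\in\cp$, the elements of $\cg$ with $r$-integral coefficients form a group containing $\cl$. Let $\cc_r$ be its reduction modulo $r$, taken modulo constants on the right. Each class has a unique representative with $c(0)=1$. If $r$ does not occur on $W$, then $\Theta_W$ permutes $\cc_r$. Given elements $s_r(x),s_r(y)\in\cc_r$, we say that $W$ is \emph{$r$-consistent} if $r$ does not occur on $W$ and $\Theta_Ws_r(x)=s_r(y)$.

\begin{Lemma}\label{lem:close}
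Consider a family of paths from $x$ to $y$, with the same length $n\le P^{1/10}$ and the same $a$. If $n=4$, then $\gamma$ takes $O(1)$ values on it. If every path is $r$-consistent for at least $\alpha\pi$ primes $r$, with $\alpha\ge P^{-1/10}$, then $\gamma$ takes $O(n^{O(1)}/\alpha)$ values.
\end{Lemma}
\begin{proof}
Fix $n_0\in J_y$. Split the family into $O(n^{O(1)})$ classes, so that $\epsilon_2(n_0)\epsilon_1(n_0)^{-1}$ is close to $1$ for any two paths of a class. For such paths put $\delta=\gamma_2^{-1}\gamma_1$. Then $\delta(0)\in\Gamma$ and
$$\epsilon_2\epsilon_1^{-1}=g_y\,\delta\,g_y^{-1}.$$
Suppose that $n=4$, or that the two paths are both $r$-consistent for more than $Cn$ primes. We show by induction on $j$ that $\delta$ takes values in $G^{(j)}$, so that $\delta=1$.

The image $\bar\delta$ of $\delta$ in $G^{(j)}/G^{(j+1)}$ equals that of $\epsilon_2\epsilon_1^{-1}$. So it has size $O(n^{O(1)})$ on $J_y$, and is small at $n_0$. If $n=4$, it is bounded and takes values in a fixed lattice on a progression of difference $O(P^8)$. As $|J_y|\gg P^{100}$, it is constant.

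In the other case, $\delta$ fixes $s_r(y)$, so $\bar\delta$ is constant modulo each of our primes $r$. For bounded $i$, the coordinates of $\bar\delta(n_0+i)-\bar\delta(n_0)$ are rational numbers of height $P^{O(n)}$. They vanish modulo more than $Cn$ primes of $\cp$, hence are zero. Again $\bar\delta$ is constant.

This constant is small and is the image of $\delta(0)\in\Gamma$, so it vanishes. This completes the induction. Finally, there are at most $2/\alpha$ subsets of $\cp$ of size at least $\alpha\pi$ with pairwise intersections at most $Cn$.
\end{proof}

Consider an edge with up prime $r$ and down prime $q$. Its inverse transport maps an $r$-integral $c$ to $\gamma_0(n/q)c(rn/q)$. This is $r$-integral, and its class in $\cc_r$ does not depend on $c$. We call this class the \emph{colour} of the edge.

If the up prime $r$ of the $i$-th edge of a path does not occur earlier, we transport this colour back to the starting point. We obtain the \emph{$i$-th colour} of the path. It depends only on the first $i$ edges.

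\subsection{Consistency along long paths}

\begin{Def}\em
A \emph{$(t,\Delta,\theta)$-system} is a probability law $\mathbf P$ on paths of length $t$, together with two families $s^0_r(x),s^1_r(y)\in\cc_r$ used at the start and at the end. We require that each path of the support be $r$-consistent for at least $\theta\pi$ primes $r$. If $m_0,m_1$ are the laws of the start $x$ and of the end $y$, we also require
$$\mathbf P(W)\le\Delta\pi^{-2t}\min(m_0(x),m_1(y)).$$
\end{Def}

We shall use two remarks. First, suppose that a measure of mass $\sigma$ satisfies the last inequality for some probability laws $m_0,m_1$, not necessarily its marginals. Repeatedly delete the starts carrying mass less than $\sigma m_0(x)/4$, and likewise the ends. At least half of the mass remains, and after normalization the inequality holds with the true marginals and $4\Delta/\sigma$. We call this \emph{pruning}. In particular the edges give a $(1,O(1),0)$-system.

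Second, a system defines a stationary reversible Markov chain, whose \emph{steps} follow $\mathbf P$ alternately forwards and backwards. If a set of paths has probability $\theta$, then $n$ successive steps all lie in it with probability at least $\theta^n$. This is the Blakley--Roy inequality~\cite{BR}: the chain built on the conditioned law has relative entropy at most $n\log(1/\theta)$.

\begin{Lemma}\label{lem:step}
Consider a $(t,\Delta,\theta)$-system with $t\le P^{1/100}$, $\log\Delta\ll t$ and $\theta\gg1$. Let $1\le K=o(\log P)$ and $\alpha=\theta^{2K+2}/2$. Then there is a $(2Kt,\Delta',\theta')$-system with
$$\Delta'=160\,t\,\Delta^{2K+2}\alpha^{-2},\qquad\theta'=\tfrac1{16}\bigl(\alpha^2/40\Delta^2\bigr)^{4/t}.$$
The same holds for the initial system, with $K=t=\alpha=1$.
\end{Lemma}
\begin{proof}
Choose $x_0$ according to $m_0$. An \emph{arm} is a run of $K+1$ steps of the chain from $x_0$. Its last step is its \emph{tail}, and $\mathbf r=(r_1,\dots,r_t)$ is the word of up primes of the tail. Take two arms, conditionally independent given $(x_0,\mathbf r)$. Together they form a path $W^+$ from $x^+$ to $y^+$. Removing the two tails leaves a path $W$ of length $2Kt$, from $x$ to $y$.

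\emph{Step 1: many colours agree.} Let $\theta_r$ be the probability that a step is $r$-consistent. By the second remark and Cauchy--Schwarz, $W^+$ is $r$-consistent with probability at least $\theta_r^{2K+2}$. By convexity, with probability at least $\alpha$, it is consistent for at least $\alpha\pi$ primes. We restrict to this event; for the initial system no restriction is needed. We also discard the pairs $(x_0,\mathbf r)$ with $\PP(\mathbf r|x_0)<\alpha\pi^{-t}/10$, losing probability at most $\alpha/10$.

The path $W^+$ is determined by $x^+$, by $\mathbf r$ and by the list $\mathbf b$ of its $(4K+2)t$ other primes. Let $m$ be the law of $x^+$. By reversibility, each remaining path has probability at most
$$10\alpha^{-1}\Delta^{2K+2}\,m(x^+)\,\pi^{-(4K+3)t}.$$
The primes of $\mathbf r$ cancel, so $y^+$ and $a$ depend only on $(x^+,\mathbf b)$. By Lemma~\ref{lem:close}, for given $(x^+,\mathbf b)$ the element $\gamma$ of $W^+$ takes $O((Kt)^{O(1)}/\alpha)$ values. Each value has $O(Kt)$ primes of $\cp$ in its denominator.

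Call $i$ \emph{clean} if $r_i$ occurs exactly twice on $W^+$ and $\gamma$ is $r_i$-integral. Fix $(x^+,\mathbf b,\gamma)$. If at least $t/2$ indices are not clean, then at least $t/4$ of the $r_i$ repeat an earlier letter or lie in a fixed set of size $O(Kt)$. The proportion of such words is at most $2^t(O(Kt)/\pi)^{t/4}\le P^{-t/5}$. Now $\Delta^K$, $1/\alpha$ and $Kt$ are all $P^{o(t)}$, so this event has probability $o(\alpha)$. Thus, with probability at least $\alpha/2$, the path remains and has more than $t/2$ clean indices.

If $i$ is clean, then $\Theta_W$ maps the $i$-th colour of the first tail to that of the second. To see this, transport $1$ along $W^+$. After the reversed $i$-th edge of the first tail, we have an $r_i$-integral element whose class is the colour of that edge. It stays $r_i$-integral up to the $i$-th edge of the second tail. It is also $r_i$-integral after that edge, since its final value $\gamma^{-1}$ is. So just before that edge its class is the colour of that edge.

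\emph{Step 2: colours as functions of prefixes.} For each vertex $v$ and each word $\mathbf u$ of length at most $t$, choose independent uniform primes $Q^0(v,\mathbf u)$ and $Q^1(v,\mathbf u)$. Keep only the paths $W^+$ whose tails have $i$-th down primes $Q^0(x,r_1\dots r_i)$ and $Q^1(y,r_1\dots r_i)$, for all $i$. A given path is kept with probability $\pi^{-2t}$. So for some choice of $Q^0,Q^1$, the kept paths with the properties of Step~1 have total probability at least $\alpha\pi^{-2t}/2$.

Let $\mathbf P_K$ be the law of $2K$ steps of the chain. A kept path is determined by $(W,\mathbf r)$, and has probability at most $10\alpha^{-1}\Delta^2\pi^{-3t}\mathbf P_K(W)$. Hence the corresponding pairs $(W,\mathbf r)$ have measure at least $\sigma:=\alpha^2/20\Delta^2$, for the product of $\mathbf P_K$ and of the uniform law on words. Moreover, the $i$-th colours of the two tails are now functions $s^0(x,r_1\dots r_i)$ and $s^1(y,r_1\dots r_i)$. We define them arbitrarily when they do not exist.

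Given $W$, call a word $\mathbf ur$ \emph{marked} if $r$ does not occur on $W$ and $\Theta_Ws^0(x,\mathbf ur)=s^1(y,\mathbf ur)$. Call $\mathbf u$ \emph{rich} if $\mathbf ur$ is marked for at least $\theta'\pi$ primes $r$. In each of our pairs, $\mathbf r$ has more than $t/2$ marked prefixes. The proportion of words with at least $t/4$ marked prefixes and no rich proper prefix is at most $2^t\theta'^{\,t/4}=\sigma/2$.

So some word $\mathbf u$, of length less than $t$, is rich for a set of paths $W$ of $\mathbf P_K$-measure at least $\sigma/2t$. Restrict $\mathbf P_K$ to this set, put $s^j_r(\cdot)=s^j(\cdot,\mathbf ur)$, and prune.
\end{proof}

\begin{Prop}\label{prop:rational}
There is a $(t,e^{O(t)},\theta)$-system with $\theta\gg1$ and $X^{20}\le P^t\le X^{O(1)}$. For this system there are rational elements $c^0_x,c^1_y\in\cg$, of height $X^{O(1)}$, such that $\Theta_W(c^0_x)\in c^1_y\Gamma$ with probability $\gg1$.
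\end{Prop}
\begin{proof}
Put $\lambda=t^{-1}\log\Delta$ and $\phi=\log(1/\theta)$. Apply Lemma~\ref{lem:step} seven times with $K=1$. Then apply it with
$$K=\min\bigl(\lfloor t/64\rfloor,\ \lfloor\log P/\sqrt{\log\log P}\rfloor\bigr),$$
reducing $K$ in the last round so as to reach the required $t$. In each of these rounds,
$$\lambda'\le(1+1/K)\lambda+O\bigl((1+\phi)t^{-1}\log t\bigr),\qquad\phi'\le8\lambda+\phi/2+O(1).$$
The second value of $K$ is used $O(\log P/\log\log P)$ times. Hence the sums of $1/K$ and of $t^{-1}\log t$ over all rounds are bounded. So $\lambda$ and $\phi$ stay bounded, which gives the system.

For its paths, $a$ and $\gamma=(g_x^a)^{-1}\epsilon^{-1}g_y$ have height $X^{O(1)}$. Discard the pairs $(x,y)$ of probability less than $X^{-3}$, and condition on one of the others. A given $a$ arises from at most $t!\,\pi^t$ paths. So it has conditional probability at most $X^3e^{O(t)}t!\,\pi^{-t}=o(1)$.

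Three independent paths have on average at least $\theta^3\pi$ common consistent primes. We can therefore fix $W_1,W_2$ with $a_1\ne a_2$ such that, with conditional probability $\gg1$, a third path $W$ shares at least $\theta^3\pi/2$ consistent primes with both.

Write $\widetilde\Theta(c)=\Theta(c)\gamma(0)$, and consider the equation
$$\widetilde\Theta_{W_1}(c)=\widetilde\Theta_{W_2}(c),\qquad c(0)=1 .$$
Solve it successively modulo $G^{(2)},G^{(3)},\dots$. At each stage one inverts the map $z(n)\mapsto z(a_1n)-z(a_2n)$ on polynomials without constant term, whose eigenvalues are $a_1^i-a_2^i\neq0$. So there is a unique solution $c$, and it is rational of height $X^{O(1)}$. Apart from $O(t)$ primes $r$, its reduction is also the unique solution modulo $r$.

Let $c'=\widetilde\Theta_{W_1}(c)$. For all but $O(t)$ of the shared primes, $c$ and $c'$ reduce to $s^0_r(x)$ and $s^1_r(y)$. Then $\widetilde\Theta_W(c)$ and $c'$ have height $X^{O(1)}$ and agree modulo $\gg\pi$ primes, so they are equal.

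The elements $c,c'$ depend on the pair $(x,y)$. But for given $x$, only $O(1)$ elements of height $X^{O(1)}$ with $c(0)=1$ can reduce to $s^0_r(x)$ for $\gg\pi$ primes. Indeed, two distinct ones agree modulo only $O(t)$ primes. The same holds for $y$. Choose $c_x^0$ and $c_y^1$ at random among these candidates.
\end{proof}

\section{Expansion and the inverse theorem}\label{sec:end}

The zero-free half-plane and Perron's formula give the following. Let $\chi$ be a character modulo $M$, with $M,|\tau|\le N^{O(1)}$. For every cell $\cp$ of width $1$ with $\min\cp\ge(\log N)^{100}$,
\begin{equation}\label{eq:qrh}
\E_{p\in\cp}\,\chi(p)p^{i\tau}\ll\frac{\ind{\chi\text{ principal}}}{1+|\tau|}+o(1).
\end{equation}
Indeed, the corresponding sum over $p\le x$, with logarithmic weights, has error term $O(x^{9/10}\log^2N)$.

\subsection{Describing the nilsequences along a path}
Concatenate steps of the chain of Proposition~\ref{prop:rational}, up to a total length $T\asymp\log X$, and use the Blakley--Roy inequality. Note that $X^{O(1)}=e^{O(T)}$. We obtain two vertices $x,y$, rational elements $c_x,c_y$ of height $X^{O(1)}$, and $e^{-O(T)}\pi^{2T}$ paths from $x$ to $y$ with $\Theta_W(c_x)\in c_y\Gamma$.

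Let $M_0=X^{O(1)}$ be a common denominator of $c_x$ and $c_y$, multiplied by a suitable constant depending on $G/\Gamma$. An edge of a path is \emph{regular} if its two primes occur only once on the path and do not divide $M_0$. The proportion of sequences of primes with at least $s$ irregular edges is at most $4^T(O(T)/\pi)^{s/2}$. So we may assume that there are $s\ll T/\log P$ irregular edges. We fix their positions and their primes, at a cost $e^{O(T)}$. Our paths now represent a proportion $e^{-O(T)}$ of all choices of the other primes.

Let $M=X^{O(1)}$ be a large fixed power of the product of $M_0$ and of the primes of the irregular edges, counted with multiplicity.

Let $W_i$ be the initial segment of length $i$ of a path, with end $x_i$ and data $\epsilon_i,a_i$. Put $h=g_xc_x$ and $\beta_i=\Theta_{W_i}(c_x)^{-1}$. Then
$$g_{x_i}=\epsilon_i\,h^{a_i}\beta_i .$$
A prime $r\nmid M$ occurs at most once on the path. Before this occurrence, $\beta_i$ is $r$-integral because $c_x$ is. After it, $\beta_i$ is $r$-integral because $c_y$ is. The primes dividing $M$ occur only on irregular edges. Hence the denominators of $\beta_i$ divide a small power of $M$, and $B_i(n):=\beta_i(n)\Gamma$ has period $M$.

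By~\eqref{eq:edge}, an edge gives $B_{i+1}(pn)=B_i(qn)$. Let $b_i\in(\Z/M)^*$ be the product of the ratios $q/p$ over the regular edges of $W_i$, and write $B_i(n)=B_i^*(b_in)$. Then $B_i^*$ does not change at a regular edge. At an irregular edge, $B^*_{i+1}(pn)=B_i^*(qn)$. This leaves $P^{O(1)}$ possibilities for $B_{i+1}^*$, since $\cl$ has index $P^{O(1)}$ in $\{\gamma:\gamma^p\in\cl\}$.

In the variable $z=a_in$, the window $J_{x_i}$ moves by $O(1)$ window lengths at each edge. In the same variable, $\epsilon_{i+1}\epsilon_i^{-1}$ is bounded on the current window. We can therefore choose inductively, with $O(1)$ options at each edge, two approximations with a fixed small accuracy:
\begin{itemize}
\item a Lipschitz cutoff $\varphi_i(z)$, supported in the window and approximating its indicator;
\item an element $\tilde\epsilon_i(z)$ of $\cg$ approximating $\epsilon_i$ on the window.
\end{itemize}
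For the second, note that $\epsilon_{i+1}\tilde\epsilon_i^{-1}$ is bounded on the new window, so it can be approximated from a net of size $O(1)$. Put
$$\Psi_i(z,b):=\varphi_i(z)\,\Xi\bigl(\tilde\epsilon_i(z)h(z)B_i^*(b)\bigr).$$
The sequence $(\Psi_i)_{i\le T}$ takes $O(1)^TP^{O(s)}=e^{O(T)}$ values. Each $\Psi_i$ is $X^{O(1)}$-Lipschitz in $z$. For fixed $z$ and $b$, the sequence $n\mapsto\Psi_i(z,bn)$ is a nilsequence of bounded complexity.

On the group $\mathbb A=\R_{>0}\times(\Z/M)^*$, with the measure $da/a$ times the uniform probability, define
$$C_\mu\Psi(a,b):=\frac1\rho\sum_n\frac{F(n)\mu(n)}n\,\ov{\Psi(an,bn)}.$$
By Proposition~\ref{prop:graph}, each of our paths satisfies
\begin{equation}\label{eq:stay}
|\log a_i|\le C,\qquad|C_\mu\Psi_i(a_i,b_i)|\ge\kappa/2\qquad(0\le i\le T),
\end{equation}
for a constant $C$.

\subsection{Proof of Theorem~\ref{th:inverse}}
For $\vartheta:\cp\to\bd$ put
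$$\mathcal S_\vartheta\Phi(a,b):=\frac1\pi\sum_{p\in\cp,\ p\nmid M}\vartheta(p)\,\Phi(ap,bp).$$
On the character $a^{i\tau}\chi(b)$, this operator acts as multiplication by $\E_p\vartheta(p)\chi(p)p^{i\tau}$.

\begin{Lemma}\label{lem:small}
Uniformly for the functions $\Psi=\Psi_i$ above, the set
$$E_\Psi:=\{(a,b):|\log a|\le C+1,\ |C_\mu\Psi(a,b)|\ge\kappa/4\}$$
has measure $o(1)$.
\end{Lemma}
\begin{proof}
Let $\Phi$ be $C_{\mu'}\Psi$, cut off to $|\log(a/P)|\le C+3$. By Lemma~\ref{lem:unif}, $\|\Phi\|_2\ll1$. Only $O(\log X)$ primes divide $M$. So, in $L^2$ on $|\log a|\le C+1$, we have $C_\mu\Psi=\mathcal S_f\Phi+o(1)$.

By the Lipschitz bound, all but $o(1)$ of the $L^2$ mass of $\Phi$ lies at frequencies $|\tau|\le X^{O(1)}$. In this range, \eqref{eq:qrh} shows that the vectors $(\chi(p)p^{i\tau})_{p\in\cp}$ are almost orthogonal, unless the characters are equal and the $\tau$ are close. By Bessel's inequality, the set of $(\tau,\chi)$ where the multiplier of $\mathcal S_f$ exceeds a fixed $\sigma>0$ has measure $O_\sigma(1)$.

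Now compute a Fourier coefficient of $\Phi$ by substituting $z=an$, and expand $\mu'=\E_d\,d\ind{d|\cdot}$. We obtain an average, with bounded total weight, of sums
$$\sum_n\frac{F(n)}n\,n^{i\tau}\,\ov{\Psi(z,bdn)}$$
over intervals with endpoints $\asymp X/Pd$. We are dealing with counterexamples to Theorem~\ref{th:inverse}, so all these sums are $o(1)$, by partial summation. Plancherel's theorem gives $\|\mathcal S_f\Phi\|_2\le O(\sigma)+o(1)$, and $\sigma$ is arbitrary.
\end{proof}

Let $\delta=X^{-C'}$ with $C'$ large. Let $\mathcal S$ be $\mathcal S_1$ followed by the average over shifts of $\log a$ in $[-\delta,\delta]$. Fix $\sigma>0$. The multiplier of $\mathcal S$ is at most $\sigma$, except when $\chi$ is principal and $|\tau|\ll1/\sigma$. This follows from~\eqref{eq:qrh} for $|\tau|\le X/\delta$, and from the average over shifts for larger $\tau$. A function $\Phi$ supported on $E_\Psi$ has Fourier coefficients $o(\|\Phi\|_2)$, by Lemma~\ref{lem:small}. Hence
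$$\|\mathcal S^*\mathcal S\,\ind{E_\Psi}\|_{L^2\to L^2}=o(1).$$

Fix a sequence $(\Psi_i)$. Let $\mathfrak p$ be the proportion of choices of the primes of the regular edges, not dividing $M$, for which~\eqref{eq:stay} holds. A regular edge multiplies $(a,b)$ by $q/p$. An irregular edge multiplies $a$ by a fixed number. If each $\log a_i$ is perturbed by $O(T\delta)$, the points of~\eqref{eq:stay} stay in $E_{\Psi_i}$, by the Lipschitz bound.

Let $U=\{|\log a|\le\delta,\ b=1\}$, which has measure $|U|\geq\delta/M$. Let $\mathcal A_i$ be $\mathcal S^*\mathcal S$ at a regular edge, and the corresponding translation at an irregular one. Then
$$\mathfrak p\,|U|\le\int_U\mathcal A_1\ind{E_{\Psi_1}}\mathcal A_2\cdots\mathcal A_T\ind{E_{\Psi_T}}\le|U|^{1/2}\,o(1)^{T-s}.$$
As $M/\delta=e^{O(T)}$ and $s=o(T)$, we get $\mathfrak p\le o(1)^T$. Summing over the $e^{O(T)}$ sequences $(\Psi_i)$, our paths form a proportion $o(1)^T$. But we found that this proportion is at least $e^{-O(T)}$. This contradiction proves Theorem~\ref{th:inverse}.\qed

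\section{Elliott's and Sarnak's conjectures}\label{sec:appl}

We use two known results.

The structure theorem of Frantzikinakis and Host \cite[Theorem~2.1]{FH1} applies to any $\bd$-valued multiplicative function on $[1,Y]$. It writes it as a function of small $U^s$ norm plus its convolution with a kernel which does not depend on the function. The spectrum of this convolution lies within $O(1/Y)$ of rationals of bounded denominator. With (N3), this gives:
\begin{itemize}
\item[(FH)] If a bounded linear combination $g$ of such functions correlates on $[1,Y]$ with a nilsequence of bounded complexity, then $|\sum_{n\le y,\,n\equiv r\,(q)}g(n)|\gg Y$ for some $y\le Y$, some $r$ and some $q\ll1$.
\end{itemize}
If moreover $g$ is multiplicative, Halász's theorem in progressions~\cite{BGS} gives $D(g,\chi(n)n^{it};Y)\ll1$, for some $\chi$ modulo $q$ and some $t\ll1$.

\begin{proof}[Proof of Theorem~\ref{th:elliott}]
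Adding a factor equal to $1$, we may assume $k\ge2$. Consider counterexamples with $A\to\infty$. The mean of $|f_1|$ up to $O(N)$ is $\gg1$, so $\sum_{p\le N}(1-|f_1(p)|)/p\ll1$.

Take $B_0$ large. For $p>B_0$, choose independently $\tilde f_i(p)=\pm f_i(p)/|f_i(p)|$ with mean $f_i(p)$, reading $0/0$ as $1$. Put $\tilde f_i(p^j)=\tilde f_i(p)^j$ for $p>B_0$, and $\tilde f_i(p^j)=f_i(p^j)$ for $p\le B_0$. The expected correlation of the $\tilde f_i$ differs from that of the $f_i$ only through integers divisible by some $p^2$ with $p>B_0$. The difference is $O(1/B_0)+o(1)$. Also $\E|\tilde f_1(p)-f_1(p)|=1-|f_1(p)|^2$. So some realization has correlation at least $\vep/4$ and satisfies
$$\sum_{p\le N}|\tilde f_1(p)-f_1(p)|/p\ll1 .$$

Let $a=\prod a_i$ and $h_i=ab_i/a_i$. Put $F_i(x)=\tilde f_i(a_ix/a)$ if $a|a_ix$, and $F_i(x)=0$ otherwise. Our sum is that of $\prod F_i(n+h_i)$ over $n\le aN$ with $a|n$. The condition $x\equiv h_2\pmod a$ is a linear combination of functions $\ind{(x,a)=d}\,\chi(x/d)$. We absorb one of these into $F_2$.

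After a subdivision into intervals $[N',e^{\delta_0}N')$ with $N'\asymp N$, Theorem~\ref{th:inverse} applies. It shows that $\tilde f_1(n)n^{i\tau}$ correlates with a nilsequence on some $[1,Y]$, with $Y=N^{1+o(1)}$ and $|\tau|\le N^{O(1)}$. By (FH) and Halász's theorem, $D(f_1,\chi(n)n^{i(t-\tau)};N)\ll1$ with $\chi$ of bounded modulus and $t\ll1$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sarnak}]
Assume $|\varphi|\le1$. For $n$ uniform in $[1,N]$, the variables $\xi_i=f(n+i)$, $i<\ell$, satisfy the hypothesis of Lemma~\ref{lem:mom} when $N$ is large. This is Theorem~\ref{th:elliott}, applied to the multiplicative functions $f^j\bar f^{j'}$, one of which is $f$ or $\bar f$. As the entropy is zero, the vectors $(\varphi(T^{n+i}x))_{i<\ell}$ have an $\vep$-net of size $e^{o(\ell)}$. Average the sum over the shifts $i<\ell$. Let $N\to\infty$, then $\ell\to\infty$, then $\vep\to0$.
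\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:real}]
If some $f_i$ is strongly aperiodic, the limit is $0$. Otherwise, by \cite[Appendix~C]{MRT}, each $f_i$ satisfies $D(f_i,\chi_i;\infty)<\infty$ for a real character $\chi_i$. Then each $f_i$ is a limit of periodic functions in the Besicovitch seminorm~\cite{DD}, and the averages converge.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dickman}]
Let $g_i$ be the indicator of $P^+(n)\le N^{\alpha_i}$, and put $F_1=g_1-\varrho(1/\alpha_1)$. These functions are invariant under multiplication by primes up to $e^{\sqrt{\log N}}$. We claim that
$$\sum_{n\le N}F_1(n+1)\prod_{i\ge2}g_i(n+i)=o(N).$$
Otherwise, by Theorem~\ref{th:inverse} and (FH), $F_1(n)n^{i\tau}$ has a sum $\gg Y$ on a progression of bounded difference in $[1,Y]$. Here $Y=N^{1+o(1)}$ and $|\tau|\le N^{O(1)}$.

If $\tau$ is bounded, this contradicts Dickman's theorem in fixed progressions, by partial summation. If $|\tau|\to\infty$, apply Halász's theorem to $g_1(n)n^{i\tau}$ or to $n^{i\tau}$. We get $D(1,\chi(n)n^{it};N^{\alpha_1})\ll1$ with $|t|\to\infty$ and $|t|\le N^{O(1)}$. This contradicts~\eqref{eq:qrh}, summed over the cells between $(\log N)^{100}$ and $N^{\alpha_1}$.

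The claim and induction on $k$ give the density with $N^{\alpha_i}$ in place of $n^{\alpha_i}$. As $\varrho$ is continuous, the two thresholds give the same density. The limit law of $(\log P^+(n+i)/\log n)_{i\le k}$ is thus a product of identical laws without atoms, so all orderings are equally likely.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ALR} E. H. El Abdalaoui, M. Lemańczyk, T. de la Rue, \emph{On spectral disjointness of powers for rank-one transformations and Möbius orthogonality}, J. Funct. Anal. 266 (2014).
\bibitem{BGS} A. Balog, A. Granville, K. Soundararajan, \emph{Multiplicative functions in arithmetic progressions}, Ann. Math. Qué. 37 (2013).
\bibitem{BR} G. R. Blakley, P. Roy, \emph{A Hölder type inequality for symmetric matrices with nonnegative entries}, Proc. Amer. Math. Soc. 16 (1965).
\bibitem{Bo} J. Bourgain, \emph{On the correlation of the Moebius function with rank-one systems}, J. Anal. Math. 120 (2013).
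\bibitem{BSZ} J. Bourgain, P. Sarnak, T. Ziegler, \emph{Disjointness of Moebius from horocycle flows}, Dev. Math. 28, Springer, 2013.
\bibitem{Ch} S. Chowla, \emph{The Riemann hypothesis and Hilbert's tenth problem}, Gordon and Breach, 1965.
\bibitem{DD} H. Daboussi, H. Delange, \emph{On multiplicative arithmetical functions whose modulus does not exceed one}, J. London Math. Soc. 26 (1982).
\bibitem{DKD} J.-M. De Koninck, N. Doyon, \emph{On the distance between smooth numbers}, Integers 11 (2011).
\bibitem{El} P. D. T. A. Elliott, \emph{On the correlation of multiplicative and the sum of additive arithmetic functions}, Mem. Amer. Math. Soc. 112 (1994).
\bibitem{EP} P. Erdős, C. Pomerance, \emph{On the largest prime factors of $n$ and $n+1$}, Aequationes Math. 17 (1978).
\bibitem{FH1} N. Frantzikinakis, B. Host, \emph{Higher order Fourier analysis of multiplicative functions and applications}, J. Amer. Math. Soc. 30 (2017).
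\bibitem{FH2} N. Frantzikinakis, B. Host, \emph{The logarithmic Sarnak conjecture for ergodic weights}, Ann. of Math. 187 (2018).
\bibitem{Ga} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).
\bibitem{GT1} B. Green, T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).
\bibitem{GT2} B. Green, T. Tao, \emph{An arithmetic regularity lemma, an associated counting lemma, and applications}, arXiv:1002.2028.
\bibitem{GT3} B. Green, T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).
\bibitem{GTZ} B. Green, T. Tao, T. Ziegler, \emph{An inverse theorem for the Gowers $U^{s+1}[N]$-norm}, Ann. of Math. 176 (2012).
\bibitem{Ka} I. Kátai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986).
\bibitem{Liu} B. Liu, \emph{Improved zero-free half-planes for the quasi-Riemann hypothesis}, arXiv:2610.12234.
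\bibitem{MRT} K. Matomäki, M. Radziwiłł, T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory 9 (2015).
\bibitem{MRTTZ} K. Matomäki, M. Radziwiłł, T. Tao, J. Teräväinen, T. Ziegler, \emph{Higher uniformity of bounded multiplicative functions in short intervals on average}, Ann. of Math. 197 (2023).
\bibitem{Mo} A. Montanari, \emph{Estimating random variables from random sparse observations}, European Trans. Telecom. 19 (2008).
\bibitem{O1} OpenAI, \emph{Ordinary two-point correlations of multiplicative functions}, preprint, 24 September 2026, github.com/openai/math.
\bibitem{O2} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 30 September 2026, github.com/openai/math.
\bibitem{Pi} C. Pilatte, \emph{Improved bounds for the Fourier uniformity conjecture}, arXiv:2604.26564.
\bibitem{RT} P. Raghavendra, N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, SODA 2012.
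\bibitem{Sa} P. Sarnak, \emph{Three lectures on the Möbius function, randomness and dynamics}, IAS lecture notes.
\bibitem{Ta} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).
\bibitem{TT1} T. Tao, J. Teräväinen, \emph{The structure of correlations of multiplicative functions at almost all scales}, Algebra Number Theory 13 (2019).
\bibitem{TT2} T. Tao, J. Teräväinen, \emph{Quantitative bounds for Gowers uniformity of the Möbius and von Mangoldt functions}, arXiv:2107.02158.
\bibitem{TZ} T. Tao, T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. 2016:13.
\bibitem{Wa} M. N. Walsh, \emph{Stability under scaling in the local phases of multiplicative functions}, arXiv:2310.07873.
\end{thebibliography}

\end{document}
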